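\documentclass{amsart}
\usepackage[scale=0.7]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propx}{Proposition}
\renewcommand{\thepropx}{\Alph{propx}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\pw}{\partial_\omega}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Destruction of Lower Dimensional KAM Tori]{Destruction of the Lower Dimensional KAM Tori on Most of a Resonant Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the resonance conjecture is false for smooth perturbations. Given any integrable Hamiltonian with positive definite Hessian, and any resonance of multiplicity at least $14$ that leaves two or more independent frequencies, we construct arbitrarily small perturbations for which no lower dimensional KAM torus survives, except for a set of frequencies of arbitrarily small measure. Convexity can be replaced by non-degeneracy. If the integrable part is analytic, the perturbations can be taken in any Gevrey class.
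\end{abstract}

\maketitle

\section{Introduction}

Consider a Hamiltonian
\begin{equation}\label{eq:H}
H(q,x,p,y)=N(p,y)+f(q,x,p,y),
\end{equation}
with angles $(q,x)\in\T^d\times\T^l$ and actions $(p,y)$ in an open set $U\subset\R^d\times\R^l$. When $f=0$ the actions are constant and the angles move with velocity $\nabla N(p,y)$. The equation $\partial_yN=0$ defines a \textit{resonant surface} of \textit{multiplicity} $l$. Any resonance of this multiplicity takes this form after a unimodular change of coordinates. Above a point where $\nabla N=(\omega,0)$, the invariant torus $\T^{d+l}$ splits into the \textit{lower dimensional tori} $\{x=\mathrm{const}\}$, each of which carries the linear flow of frequency $\omega\in\R^d$.

A small perturbation usually breaks this foliation. The \textit{resonance conjecture} predicts that some of its leaves remain: if $N$ is convex, or just non-degenerate, then for most $\omega$ at least $l+1$ tori of frequency $\omega$ should survive \textit{any} small perturbation \cite{KP,CKLY,CG}. For $d=1$ the tori are periodic orbits, and in the convex case this is a theorem of D.~Bernstein and A.~Katok \cite{BK}, valid for $C^2$ perturbations. For $d\geq2$ the problem has been studied mainly in the analytic category, where Z.~Tong, Y.~Qin and Y.~Li \cite{TQL} have recently obtained $l+1$ tori along every fixed analytic family of perturbations.

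In KAM theory analyticity is normally a convenience, which can be traded for a finite number of derivatives \cite{Po}. The purpose of this work is to show that here it is essential. If $d\geq 2$ and $l$ is large enough, a smooth perturbation of any convex $N$ may leave no KAM torus at all for most frequencies.

\subsection{Perturbation of a resonant surface}\label{sc:example}

Take $N=\frac12|p|^2+\frac12|y|^2$ and $f=f(x)$. Every critical point $x_0$ of $f$ gives an invariant torus $\T^d\times\{(x_0,\omega,0)\}$ for every $\omega$, and a function on $\T^l$ has at least $l+1$ critical points. For general $f$, the tori of frequency $\omega$ are the critical points of an action functional on maps defined on $\T^d$. One would like to reduce this functional to a function on $\T^l$ by eliminating the non-constant Fourier modes. A mode cannot be eliminated if a normal frequency of the torus equals $\langle k,\omega\rangle$ for some $k\in\Z^d$, and it must then be kept as a variable.

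The following example shows how a critical point can be lost in this way. Let $n\geq1$ be an integer, $s\in\R$, $Z_1,Z_2\in\C$, and
\begin{equation}\label{eq:toy}
F=\tfrac12s^2+sX+\beta\re(Z_1+\sqrt n\,Z_2),\qquad X=\tfrac12\big(|Z_1|^2-n|Z_2|^2\big).
\end{equation}
Think of $Z_1,Z_2$ as two resonant modes, and of $s$ as a variable that detunes them. For $\beta=0$, the non-degenerate critical point of $\frac12s^2$ gives a cone of critical points $\{s=0,\ X=0\}$. For $\beta\neq0$ there is no critical point. Indeed, the equations in $Z$ read $sZ_1=-\beta$ and $\sqrt n\,sZ_2=\beta$, so that $s\neq0$ and $X=0$, whereas the equation in $s$ reads $s+X=0$.

We will produce this situation for most $\omega$ simultaneously, and near every torus of the system, including the tori created by the construction itself.

\subsection{Previous results}

Under non-degeneracy assumptions on the perturbation, surviving tori were found by D.~Treshchev \cite{Tr}, H.~Eliasson \cite{El}, C.~Cheng and S.~Wang \cite{CW}, F.~Cong, T.~K\"upper, Y.~Li and J.~You \cite{CKLY}, and Y.~Li and Y.~Yi \cite{LY}. See also \cite{QLY} for non-degeneracy at higher order.

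For arbitrary analytic perturbations, the case $l=1$ was treated by C.~Cheng \cite{C1,C2} for convex Hamiltonians, and in \cite{PK,CFG} for some non-convex ones. F.~Trujillo \cite{T}, whose paper is the starting point of this one, considered any number of resonances for a class of non-convex Hamiltonians, by means of a KAM scheme with a counter-term. L.~Corsi and G.~Gentile \cite{CG} obtained one torus for any number of forced rotators under a reversibility hypothesis. This hypothesis removes from the linearized equations a term of first order in the time derivative. Terms of this kind, which we call \textit{magnetic}, are central to our construction.

The most general positive result is that of \cite{TQL}. Let $N$ be analytic with invertible Hessian, and let $f=\epsilon P(q,x,p,y,\epsilon)$, with $P$ fixed and analytic in all its arguments. Then there are at least $l+1$ analytic tori of frequency $\omega$ for all $\omega$ outside a set whose measure tends to zero with $\epsilon$. The proof starts from formal series in $\epsilon$ and uses complex analysis to dispose of the remainders. It does not apply to smooth perturbations.

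\subsection{Resonant surfaces with almost no surviving tori}

By a \textit{KAM torus} we mean one whose parametrization satisfies a bound in $C^{2d}$ prescribed before the perturbation is chosen. The bound may be as large as we please. This is much less than what a KAM scheme provides, namely closeness to an unperturbed torus.

Our main result, Theorem \ref{thm:main}, states that for $d\geq2$ and $l\geq14$ every non-degenerate $N$ has arbitrarily $C^\infty$-small perturbations for which the frequencies of the KAM tori form a set of arbitrarily small measure. Theorem \ref{thm:family} obtains the same effect, for all $\epsilon>0$, along a single smooth or Gevrey family $N+\epsilon P$. In the setting of \cite{TQL}, it is then the frequencies \textit{with} a torus whose measure tends to zero.

Let us state the limits of these results. We do not exclude tori that violate the prescribed bound. Our perturbations are not small in an analytic norm, so there is no conflict with the analytic statements quoted above. We do not expect the number $14$ to be optimal. On the other hand, the condition $d\geq2$ is necessary, by \cite{BK}.

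Some ingredients of the proof are classical: guiding centres in a constant magnetic field, gyroscopic stabilization, and the destruction of a linear elliptic torus by a resonant force. Normal frequencies that are rational multiples of an internal one are familiar from Zoll metrics, the starting point of A.~Katok's examples \cite{Ka}. An action variable is used as a parameter that brings frequencies into resonance in the smooth examples of H.~Eliasson, B.~Fayad and R.~Krikorian \cite{EFK}.

\section{Statements of the main results}

\subsection{Notations}

Let $\T=\R/2\pi\Z$. Throughout the paper we fix
\begin{equation}\label{eq:r}
d\geq2,\qquad r=2d,\qquad \tau=d-\tfrac34,\qquad\text{so that}\quad \tau>d-1,\quad r>2\tau+1 .
\end{equation}
We write $|A|$ for the Lebesgue measure of $A\subset\R^d$, $e_1=(1,0,\dots,0)\in\Z^d$, $|k|_+=\max\{1,|k|\}$ and $\pw=\langle\omega,\partial_\theta\rangle$. For a function $g$ on $\T^d$ we denote its mean by $[g]$ and its $L^2$ norm by $\|g\|$, and we put $\tilde g=g-[g]$. Spaces of smooth functions carry the topology of uniform convergence of all derivatives on compact sets.

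Our phase spaces $\cM$ are open subsets of $\T^d\times\T^l\times\R^d\times\R^l\times\C^j$, for various $l,j\geq0$, with coordinates $(q,x,p,y,z)$. The Hamiltonian vector field $X_H$ is given by
\[
(\dot q,\dot x)=\partial_{(p,y)}H,\qquad(\dot p,\dot y)=-\partial_{(q,x)}H,\qquad\dot z_\nu=2i\,\partial H/\partial\bar z_\nu .
\]
Thus $J_\nu=\frac12|z_\nu|^2$ is the action conjugate to $\arg z_\nu$. A map between phase spaces is \textit{Poisson} if it preserves Poisson brackets. A Poisson map $\Psi$ sends orbits of $H\circ\Psi$ to orbits of $H$.

A map $\phi:\T^d\to\cM$ is \textit{admissible} if its $(q,x)$ component is homotopic to $\theta\mapsto(\theta,0)$. An \textit{invariant torus of frequency $\omega$} is an admissible $C^1$ map with $\pw\phi=X_H\circ\phi$. Given a compact set $E\subset\cM$ and $R>0$, the \textit{bounded family} $\cK=\cK(E,R)$ consists of the admissible maps with image in $E$ whose derivatives of orders $1$ to $r$ are bounded by $R$ in $L^\infty$. We let $\cT(H,\cK)$ be the set of pairs $(\omega,\phi)\in\R^d\times\cK$ such that $\phi$ is an invariant torus of frequency $\omega$, and we put
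\[
\cF(H,\cK)=\{\omega\in\R^d\mid(\omega,\phi)\in\cT(H,\cK)\text{ for some }\phi\}.
\]
Both sets are compact (Lemma \ref{lem:compact}).

A function $N\in C^\infty(U)$ is \textit{non-degenerate of signature $(l_+,l_-)$}, where $l_++l_-=l$, if at every point $D^2N$ is invertible and $\partial_y^2N$ has $l_+$ positive and $l_-$ negative eigenvalues. If $D^2N$ is positive definite, the signature is $(l,0)$.

\subsection{Statements}

In the following statements $\cM=\T^{d+l}\times U$ and $E=\T^{d+l}\times U_0$, where $U_0\subset U$ is an arbitrary compact set. We begin with the convex case.

\begin{thm}\label{thm:convex}
Suppose $d\geq2$ and $l\geq14$, and let $N\in C^\infty(U)$ have positive definite Hessian. For any $R,\delta>0$ and any integer $j$ there exists $f\in C^\infty(\cM)$ with $\|f\|_{C^j}<\delta$ such that, for all $\omega$ outside a set of measure less than $\delta$, the Hamiltonian $N+f$ has no invariant torus of frequency $\omega$ in $\cK(E,R)$.
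\end{thm}

After multiplying $f$ by a cut-off function, this is a special case of our main result.

\begin{thm}\label{thm:main}
Suppose $d\geq2$, and let $N\in C^\infty(U)$ be non-degenerate of signature $(l_+,l_-)$. Assume that $l\geq14$, or that $l_+\geq4$ and $l_-\geq2$. Then for any $R,\delta>0$ the set
\[
\big\{f\in C^\infty(\cM)\ \big|\ |\cF(N+f,\cK(E,R))|<\delta\big\}
\]
is open in the $C^1$ topology and contains $0$ in its $C^\infty$ closure.
\end{thm}

Since this set is open, it contains trigonometric polynomials with polynomial coefficients that are arbitrarily $C^\infty$-small. Hence, even for analytic perturbations, the survival of KAM tori cannot be guaranteed by a smallness condition on finitely many derivatives.

\begin{thm}\label{thm:family}
Let $N$ be as in Theorem \ref{thm:main}, and let $R,\delta:(0,1]\to(0,\infty)$ be continuous. There exists $P\in C^\infty(\cM\times\R)$, flat at $\epsilon=0$, such that
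\[
\big|\cF\big(N+\epsilon P(\cdot,\epsilon),\,\cK(E,R(\epsilon))\big)\big|<\delta(\epsilon)\qquad\text{for all }0<\epsilon\leq1.
\]
If $N$ is analytic and $\alpha>1$, then $P$ can be chosen Gevrey of order $\alpha$.
\end{thm}

For instance, one can take $R(\epsilon)=e^{1/\epsilon}$ and $\delta(\epsilon)=e^{-1/\epsilon}$.

\begin{proof}
For $j\geq0$ let $R_j$ be the maximum of $R$, and $\delta_j$ the minimum of $\delta$, on $[2^{-j-1},1]$. Put $\cK_j=\cK(E,R_j)$ and $L=1+\max_{U_0}|\partial_pN|$, and choose $w_j>0$ with $4w_j(2L)^{d-1}<\delta_j/3$. Let $U_1\subset U$ be a compact neighbourhood of $U_0$, and let $\chi$ be a smooth function equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Define $\chi_{-1}=0$ and
\[
\chi_j(p,y,\epsilon)=\chi\big((\partial_{p_1}N(p,y)-\kappa_j(\epsilon))/w_j\big),
\]
where the smooth function $\kappa_j$ is chosen so that, on $U_1$, $\chi_j=0$ for $\epsilon\leq2^{-j-1}$ and $\chi_j=1$ for $\epsilon\geq2^{-j}$. By Theorem \ref{thm:main} there are arbitrarily small functions $f_j$, supported in $\T^{d+l}\times U_1$, with $|\cF(N+f_j,\cK_j)|<\delta_j/3$. If they are small enough, the series
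\[
P=\sum_{j\geq0}\epsilon^{-1}(\chi_j-\chi_{j-1})f_j
\]
converges in $C^\infty$. Its sum vanishes for $\epsilon\leq0$.

Let $2^{-j-1}\leq\epsilon\leq2^{-j}$, so that $\epsilon P=\chi_jf_j+(1-\chi_j)f_{j+1}$. On an invariant torus of $N$ we have $\partial_pN=\omega$. By Lemma \ref{lem:compact}, if $f_j$ and $f_{j+1}$ are small enough, then every $(\omega,\phi)\in\cT(N+\epsilon P,\cK_j)$ satisfies $|\omega|\leq L$, and $|\partial_{p_1}N-\omega_1|<w_j$ on the image of $\phi$. Unless $|\omega_1-\kappa_j(\epsilon)|\leq2w_j$, the map $\phi$ is therefore an invariant torus of $N+f_j$ or of $N+f_{j+1}$. The three cases together account for a set of frequencies of measure less than $\delta_j$. The Gevrey statement is proved in the Appendix.
\end{proof}

Sections \ref{sc:main} to \ref{sc:lemmata} contain the proof of Theorem \ref{thm:main}.

\subsection{Outline of the proof}

We apply finitely many perturbations, each much smaller than the previous ones. By compactness, the tori in $\cK$ after a step are close to those before it, so each step need only be defined near the latter.

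We first use six of the $l$ resonant directions to create a magnetic field and a potential. Near every remaining torus, the Hamiltonian then reduces to an explicit normal form. This normal form has an action variable $s$ without twist, and two oscillators whose frequencies are exactly $\lambda$ and $-n\lambda$, where $\lambda$ depends on $s$. If the signature has two negative directions, we can take $n=1$. In the convex case both oscillators have positive energy, and the ratio $1:-n$ appears only in a frame rotating with $q_1$, with $n$ large.

Next we add a weak potential in $s$, whose critical point follows the resonance $\lambda=\langle k_*,\omega\rangle$ as $\omega$ varies. The tori in $\cK$ now fall into finitely many classes, of two types. For the first type both oscillators are resonant, and a force as in \eqref{eq:toy} removes the class. For the second type, which occurs only if $n>1$, just the second oscillator is resonant. We cannot remove such a class directly. However, it lies on a resonant surface of a new integrable Hamiltonian, whose signature has one more negative direction. We therefore repeat the construction, with the signatures
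\[
(l,0)\ \longrightarrow\ (l-5,1)\ \longrightarrow\ (l-10,2).
\]
At the third round we can take $n=1$, and nothing is left.

\subsection{Normal form}\label{sc:nf}

Let $N\in C^\infty(U)$ be non-degenerate of signature $(l_+,l_-)$, where we allow $l=0$. Let $n\geq1$ be an integer, $0<a<1/n$ and $b=\pm1$. Let $S$ be an open interval, $s_-<s_+$ two points of $S$, and $W,\mu\in C^\infty(S)$ two functions such that
\begin{enumerate}[(N1)]
\item $W=0$ on $[s_-,s_+]$, $bW'>0$ for $s>s_+$, and $bW'<0$ for $s<s_-$;
\item $\mu'>0$ on $(s_-,s_+)$, $\mu'=0$ elsewhere, and $\mu'$ is monotone near $s_-$ and near $s_+$.
\end{enumerate}
We add to $(q,x,p,y)$ a resonant angle $\psi\in\T$, its conjugate action $s\in S$, and $z\in\C^2$. Put
\[
X=J_1-nJ_2,\qquad I=(p+aXe_1,\,y).
\]
The Hamiltonian
\begin{equation}\label{eq:nf}
H=N(I)+W(s)+\mu(s)X,
\end{equation}
defined where $I\in U$, is called a \textit{normal form of signature $(l_+,l_-)$ and weight $n$}. With $\mu_\pm=\mu(s_\pm)$, condition (N2) gives a constant $c>0$ such that
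\begin{equation}\label{eq:ends}
\mu'(s)\geq c\min\{\mu(s)-\mu_-,\ \mu_+-\mu(s)\}.
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sc:main}

\subsection{Fragile Hamiltonians}

We say that $H\in C^\infty(\cM)$ is \textit{fragile on $(\cK,D)$}, where $D\subset\R^d$ is closed, if for every $\delta>0$ there are arbitrarily small $f\in C^\infty(\cM)$ with $|\cF(H+f,\cK)\cap D|<\delta$. We say that $H$ is \textit{fragile} if it is fragile on $(\cK,\R^d)$ for every bounded family $\cK$.

A compact set $D\subset\R^d$ is \textit{good} if it is totally disconnected and there exists $\gamma>0$ such that
\begin{equation}\label{eq:dioph}
|\langle k,\omega\rangle|\geq\gamma|k|^{-\tau}\qquad\text{for all }\omega\in D,\ k\in\Z^d\setminus\{0\}.
\end{equation}
Since $\tau>d-1$, and since $(\R\setminus\mathbb Q)^d$ is totally disconnected and has full measure, good sets fill every ball up to an arbitrarily small measure. We will use two simple facts.
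\begin{enumerate}[(F1)]
\item To prove that $H$ is fragile, it suffices to prove that it is fragile on $(\cK,D)$ for every $\cK$ and for all $D$ in a collection of sets with this filling property. Indeed, $\cF(H+f,\cK)$ stays in a fixed ball when $f$ is small.
\item A $C^\infty$ limit of Hamiltonians that are fragile on $(\cK,D)$ is fragile on $(\cK,D)$.
\end{enumerate}

Let $\cT(H,\cK,D)$ be the part of $\cT(H,\cK)$ where $\omega\in D$. The \textit{support} of a set of tori is the union of their images. A \textit{partition} of $\cT(H,\cK,D)$ is a decomposition into finitely many compact \textit{classes} with pairwise disjoint supports. Notice that two invariant tori with a common point have the same frequency, since they share an orbit and $\omega$ is the rotation vector of its $q$ component.

\subsection{Reduction to the normal form}

\begin{propx}\label{prop:A}
Let $N$ be non-degenerate of signature $(l_+,l_-)$. Then $N$ is fragile in each of the following cases.
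\begin{enumerate}[(a)]
\item $l_+\geq6$, and all normal forms of signature $(l_+-6,l_-)$ are fragile.
\item $l_+\geq4$, $l_-\geq2$, and all normal forms of weight $1$ are fragile.
\end{enumerate}
\end{propx}

\subsection{Destruction of the tori of the normal form}

\begin{propx}\label{prop:B}
A normal form of signature $(l_+,l_-)$ and weight $n$ is fragile if $n=1$, or if all non-degenerate integrable Hamiltonians of signature $(l_++1,l_-+1)$ are fragile.
\end{propx}

\subsection{Proof of Theorem \ref{thm:main}}

Call a signature fragile if all non-degenerate integrable Hamiltonians with this signature are fragile. By Propositions \ref{prop:A}(b) and \ref{prop:B}, $(l_+,l_-)$ is fragile if $l_+\geq4$ and $l_-\geq2$. By Propositions \ref{prop:A}(a) and \ref{prop:B}, it is fragile if $l_+\geq6$ and $(l_+-5,l_-+1)$ is fragile. Hence $(l_+,1)$ is fragile for $l_+\geq9$, and $(l_+,0)$ is fragile for $l_+\geq14$.

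Changing the sign of the Hamiltonian exchanges $l_+$ and $l_-$ and replaces $\omega$ by $-\omega$. If $l\geq14$ we may therefore assume $l_+\geq l_-$, and one of the three cases above applies. The openness assertion follows from Lemma \ref{lem:compact}. \qed

\section{Proof of Proposition \ref{prop:B}}

Let $H$ be the normal form \eqref{eq:nf}. By Lemma \ref{lem:local}, we may assume that $U$ is a small neighbourhood of a point $I_0$ with $\nabla N(I_0)=(\omega_0,0)$ and $\omega_0$ non-resonant. Since $d\geq2$, the numbers $\langle k,\omega_0\rangle$, $k\in\Z^d$, are dense in $\R$. Choose $k_*\in\Z^d$ with $\mu_-<\langle k_*-ae_1,\omega_0\rangle<\mu_+$. If $U$ is small enough, the equation
\[
\mu(s_*(I))=\langle k_*-ae_1,\partial_pN(I)\rangle
\]
defines a smooth function $s_*$ on $U$, with values in a compact subinterval of $(s_-,s_+)$. For $\eta>0$ let
\[
H_\eta=G(I,s,X):=N(I)+W(s)+\mu(s)X+\tfrac12b\eta\,(s-s_*(I))^2 .
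\]
We write $\partial_IG=(\partial_pG,\partial_yG)$.

Fix $\cK=\cK(E,R)$ and a good set $D$ on which, in addition to \eqref{eq:dioph},
\begin{equation}\label{eq:dioph2}
|\langle k+nae_1,\omega\rangle+n\mu_\pm|\geq\gamma|k|_+^{-\tau}\qquad\text{for all }k\in\Z^d.
\end{equation}
Since $0<na<1$, we have $|k+nae_1|\geq c|k|_+$. As $\sum|k|_+^{-\tau-1}<\infty$, such sets still fill every ball up to an arbitrarily small measure. By (F1) and (F2), it suffices to show that $H_\eta$ is fragile on $(\cK,D)$ for all small $\eta$. In Sections \ref{sc:classes} and \ref{sc:II}, the constants $c,C>0$ depend neither on $\eta$ nor on the torus under consideration.

\subsection{The tori of $H_\eta$}\label{sc:classes}

For $\omega\in\R^d$ and $s\in S$ put
\[
\lambda=a\omega_1+\mu(s),\qquad\Delta=\lambda-\langle k_*,\omega\rangle .
\]

\begin{lem}\label{lem:detuning}
Let $\eta$ be small and $\omega\in\R^d$. Consider a point of $E$ with $s\in[s_-,s_+]$, and put $e=|\partial_IG-(\omega,0)|$. Then
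\[
c|s-s_*(I)|-Ce\leq|\Delta|\leq C|s-s_*(I)|+Ce .
\]
\end{lem}

\begin{proof}
By the definition of $s_*$,
\[
\Delta=\mu(s)-\mu(s_*(I))+\langle k_*-ae_1,\partial_pN(I)-\omega\rangle .
\]
Now $|\partial_pN(I)-\omega|\leq e+C\eta|s-s_*(I)|$. Moreover, $|\mu(s)-\mu(s_*(I))|$ is comparable to $|s-s_*(I)|$, because $s_*$ stays in a compact subinterval of $(s_-,s_+)$.
\end{proof}

Let $(\omega,\phi)\in\cT(H_\eta,\cK,D)$. The first integrals $p,y,s,J_1,J_2$ are constant on the torus. The angles thus have constant velocities, and admissibility gives $q=\theta+\mathrm{const}$ and
\begin{equation}\label{eq:rot}
\partial_IG=(\omega,0),\qquad\partial_sG=W'(s)+\mu'(s)X+b\eta(s-s_*(I))=0 .
\end{equation}
By (N1) and (N2), the last equation has no solution with $s\notin(s_-,s_+)$. Hence $\mu'(s)>0$ and $W'(s)=0$, and Lemma \ref{lem:detuning} yields
\begin{equation}\label{eq:key}
c\eta|\Delta|\leq\mu'(s)|X|\leq C\eta|\Delta| .
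\end{equation}
The remaining equations are $\pw z_1=i\lambda z_1$ and $\pw z_2=-in\lambda z_2$. Each $z_\nu$ is therefore zero or a single Fourier mode. We say that the torus is
\begin{itemize}
\item of \textit{type I} and \textit{index} $k$, if $\lambda=\langle k,\omega\rangle$ with $k\in\Z^d$;
\item of \textit{type II} and \textit{index} $k$, if $-n\lambda=\langle k,\omega\rangle$ with $k\in\Z^d\setminus n\Z^d$.
\end{itemize}
Since $\omega$ is non-resonant, the type and the index are unique. There are no tori of type II when $n=1$.

\begin{lem}\label{lem:classes}
Every torus in $\cT(H_\eta,\cK,D)$ is of type I or II. For type II we have $z_1=0$ and $z_2\neq0$. Except for type I and index $k_*$, we have $X\neq0$ and
\begin{equation}\label{eq:k}
\eta\,|k|_+^{2r-\tau}\leq C.
\end{equation}
The tori of given type and index are the classes of a partition.
\end{lem}

\begin{proof}
If the torus is not of type I, then $z_1=0$ and $\Delta\neq0$. By \eqref{eq:key}, $X\neq0$. Hence $z_2\neq0$ and the torus is of type II.

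For type I we have $\Delta=\langle k-k_*,\omega\rangle$, and for type II we have $n\Delta=-\langle k+nk_*,\omega\rangle$. Apart from the excluded case, \eqref{eq:dioph} and \eqref{eq:key} give $|X|\geq c\eta|k|_+^{-\tau}$. On the other hand, one of $z_1,z_2$ is a Fourier mode of index $k$ or $-nk$ with amplitude at least $c|X|^{1/2}$. Since $\phi\in\cK$, this gives $|X|\leq C|k|_+^{-2r}$, and \eqref{eq:k} follows.

Thus only finitely many indices occur, and each class is defined by a closed condition. Two tori with a common point have the same $\omega$ and $s$, so they belong to the same class.
\end{proof}

\subsection{Tori of type II}\label{sc:II}

Consider the class of type II and index $k$. On $\{z_2\neq0\}$ put
\[
J=-X/n,\qquad\varphi=\arg z_2-\langle k,q\rangle,\qquad P=p+kJ .
\]
Then $\{q_i,P_j\}=\delta_{ij}$ and $\{\varphi,J\}=1$, and all other brackets between these functions vanish. Hence
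\[
\Psi=(q;\varphi,\psi,x;P;J,s,y)
\]
is a Poisson map into a phase space with $l+2$ resonant angles, and $H_\eta=N'\circ\Psi$, where
\[
N'(P;J,s,y)=G\big((P-(k+nae_1)J,\,y),\ s,\ -nJ\big).
\]
On the tori of the class $\varphi$ is constant, so their images under $\Psi$ are admissible.

\begin{lem}\label{lem:signature}
For $\eta$ small and for every class of type II, $N'$ is non-degenerate of signature $(l_++1,l_-+1)$ near the image under $\Psi$ of the support of the class.
\end{lem}

\begin{proof}
At a point of the support,
\[
G_{II}=D^2N+O(\eta),\quad G_{Is}=O(\eta),\quad G_{ss}=O(\eta+|X|),\quad G_{sX}=\mu'(s),\quad G_{IX}=0,\quad G_{XX}=0.
\]
So $\det D^2G=-\mu'(s)^2\det G_{II}\neq0$. Since $N'$ is obtained from $G$ by an invertible linear substitution, $D^2N'$ is invertible.

Put $K=|k|_+$. From $-n\mu(s)=\langle k+nae_1,\omega\rangle$, \eqref{eq:dioph2} and \eqref{eq:ends}, we get $\mu'(s)\geq cK^{-\tau}$. Then $|X|\leq C\eta K^\tau$ by \eqref{eq:key}. In the Hessian of $N'$ with respect to $(J,s,y)$, the block $N'_{yy}=\partial_y^2N+O(\eta)$ has signature $(l_+,l_-)$, while $N'_{Jy}=O(K)$ and $N'_{sy}=O(\eta)$. The Schur complement of $N'_{yy}$ is therefore
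\[
\begin{pmatrix}O(K^2)&-n\mu'(s)+O(\eta K)\\-n\mu'(s)+O(\eta K)&O(\eta K^\tau)\end{pmatrix}.
\]
Its determinant is $-n^2\mu'(s)^2\big(1+O(\eta K^{2+3\tau})\big)$. By \eqref{eq:r} we have $2+3\tau<2r-\tau$, so \eqref{eq:k} shows that $\eta K^{2+3\tau}\to0$ as $\eta\to0$, uniformly over the classes. The determinant is thus negative, and the Schur complement has signature $(1,1)$.
\end{proof}

\subsection{Tori of type I}

We now fix a small $\eta$, and allow constants to depend on it. For each index $k$ of a class of type I, choose a cut-off function $\chi_k$ equal to $1$ near the support of the class. We take the supports of these functions to be disjoint from each other and from the tori of type II. For $\beta>0$ define
\[
H_{\eta,\beta}=H_\eta+\beta\sum_k\chi_k\re\big(z_1e^{-i\langle k,q\rangle}+\sqrt n\,z_2e^{in\langle k,q\rangle}\big).
\]

\begin{lem}\label{lem:force}
For $\beta$ small, $\cT(H_{\eta,\beta},\cK,D)$ consists of the tori of type II of $H_\eta$.
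\end{lem}

\begin{proof}
The tori of type II are unaffected by the perturbation. Suppose that there are other tori along a sequence $\beta\to0$. By Lemma \ref{lem:compact}, we may assume that they converge to a torus in $\cT(H_\eta,\cK,D)$. If the limit were of type II, they would eventually avoid the supports of the $\chi_k$, and so they would themselves be tori of $H_\eta$ of type II. Hence the limit is of type I, with some index $k$, and we may assume that $\chi_k=1$ near all the tori of the sequence. Below, $o(\cdot)$ refers to this sequence.

Make the symplectic change of variables
\[
Z_1=z_1e^{-i\langle k,q\rangle},\qquad Z_2=z_2e^{in\langle k,q\rangle},\qquad P=p+kX.
\]
The Hamiltonian becomes
\[
G\big((P+(ae_1-k)X,\,y),\ s,\ X\big)+\beta\re(Z_1+\sqrt n\,Z_2).
\]
Thus $P,y,s$ are constant on each torus, and $I$ is an affine function of $X$ there. Admissibility gives
\begin{equation}\label{eq:rot2}
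[\partial_IG]=(\omega,0),\qquad[\partial_sG]=0 .
\end{equation}
Put $\Lambda=\mu(s)+\langle ae_1-k,\partial_pG\rangle$. The equations for $Z=(Z_1,Z_2)$ are
\begin{equation}\label{eq:Z}
\pw Z_1=i(\Lambda Z_1+\beta),\qquad\pw Z_2=i(-n\Lambda Z_2+\sqrt n\,\beta).
\end{equation}
By \eqref{eq:rot2} we have $[\Lambda]=\lambda-\langle k,\omega\rangle$, and this tends to $0$.

From \eqref{eq:Z} we get $\pw X=\beta\im(Z_1-n^{3/2}Z_2)$. The right-hand side must have zero mean, so we may replace $Z$ by $\tilde Z$ in it. On each torus $\Lambda$ is a function of $X$ with uniformly bounded derivative. Hence
\begin{equation}\label{eq:osc}
\|\tilde\Lambda\|\leq C\|\tilde X\|\leq C\beta\,\|\pw^{-1}\tilde Z\| .
\end{equation}
The functions $Z$ are bounded in $L^\infty$ and in $H^r$. In particular $\|\pw^{-1}\tilde Z\|\leq C$, and \eqref{eq:Z} and \eqref{eq:osc} give
\[
\nu:=\|\pw Z\|\leq C\big(|[\Lambda]|+\beta\big)\longrightarrow0 .
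\]
By Lemma \ref{lem:interp},
\begin{equation}\label{eq:small}
\|\pw^{-1}\tilde Z\|=o(1),\qquad\|\tilde Z\|^2=o(\nu),\qquad\varrho:=\|\tilde Z\|\,\|\pw^{-1}\tilde Z\|=o(\nu).
\end{equation}

Now average \eqref{eq:Z}. Since $|[\tilde\Lambda\tilde Z]|\leq C\beta\varrho$ by \eqref{eq:osc}, we obtain
\[
[\Lambda][Z_1]=-\beta\,(1+O(\varrho)),\qquad\sqrt n\,[\Lambda][Z_2]=\beta\,(1+O(\varrho)).
\]
It follows that $0<\beta\leq C|[\Lambda]|$, and hence that $\nu\leq C|[\Lambda]|$. The leading terms of $|[Z_1]|^2$ and $n|[Z_2]|^2$ cancel, so
\[
2[X]=|[Z_1]|^2-n|[Z_2]|^2+\|\tilde Z_1\|^2-n\|\tilde Z_2\|^2=O(\varrho)+O(\|\tilde Z\|^2).
\]
Together with \eqref{eq:osc} and \eqref{eq:small}, this gives
\begin{equation}\label{eq:X}
|[X]|+\|\tilde X\|=o(|[\Lambda]|),\qquad[\Lambda]\neq0 .
\end{equation}

If $k\neq k_*$, then $[X]$ converges to the value of $X$ on the limit torus. This value is non-zero by Lemma \ref{lem:classes}, which contradicts \eqref{eq:X}.

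If $k=k_*$, then $[\Lambda]=\Delta$. We eventually have $s\in(s_-,s_+)$, as on the limit torus. Consider a point of the torus where $X=[X]$. By \eqref{eq:rot2}, at this point
\[
|\partial_IG-(\omega,0)|\leq C\|\tilde X\|,\qquad|\mu'(s)[X]+b\eta(s-s_*(I))|\leq C\|\tilde X\| .
\]
Lemma \ref{lem:detuning} now gives $|\Delta|\leq C(|[X]|+\|\tilde X\|)$, which again contradicts \eqref{eq:X}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:B}]
If $n=1$, Lemma \ref{lem:force} shows that $\cT(H_{\eta,\beta},\cK,D)$ is empty. If $n>1$, it is partitioned into the classes of type II. Near each of them $H_{\eta,\beta}=N'\circ\Psi$, and a suitable restriction of $N'$ is fragile by Lemma \ref{lem:signature} and the hypothesis. By Lemma \ref{lem:transfer}, $H_{\eta,\beta}$ is fragile on $(\cK,D)$. In both cases we conclude by (F2), letting first $\beta$ and then $\eta$ tend to $0$.
\end{proof}

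\section{Proof of Proposition \ref{prop:A}}

Put $\varsigma=1$ in case (a) and $\varsigma=-1$ in case (b). In this section $I=(p,y)$. By Lemma \ref{lem:local}, we may assume that $U$ is a small box around a point $I_0$ with $\nabla N(I_0)=(\omega_0,0)$ and $\omega_0$ non-resonant. We will shrink $U$ finitely many times, so that all the functions below are defined near its closure. After changing the signs of $q_1$, $p_1$ and $\theta_1$ if necessary, we may assume that $\partial_{p_1}N(I_0)>0$.

\subsection{Adapted coordinates}

There are subspaces $L_5\subset L_6\subset\R^l$, of dimensions $5$ and $6$, on which $\partial_y^2N(I_0)$ has signatures $(5,0)$ and $(6,0)$ in case (a), and $(3,2)$ and $(4,2)$ in case (b). These conditions are open, so the subspaces can be taken rational. After a unimodular change of $(x,y)$, they are spanned by the first coordinate vectors. Write
\[
y=(\hat y,s,y')\in\R^5\times\R\times\R^{l-6},\qquad x=(\hat x,\psi,x').
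\]

Let $N_0(p,y')$ be the critical value of $N$ with respect to $(\hat y,s)$, near $I_0$. Its Hessian is a Schur complement in $D^2N$. Hence $N_0$ is non-degenerate, of signature $(l_+-6,l_-)$ in case (a) and $(l_+-4,l_--2)$ in case (b). We may assume that $\nabla N_0$ has a Lipschitz inverse. Since $\partial_{p_1}N_0>0$, the equation
\[
N(p,y)=N_0(p+Te_1,\,y')
\]
defines a smooth function $T(I)$ near $I_0$. As a function of $(\hat y,s)$, it has a non-degenerate critical point with critical value $0$. At $I_0$, its Hessian in these variables is a positive multiple of that of $N$. The Morse lemma with parameters, applied first to $\hat y$ and then to $s$, gives
\[
T=\tfrac12Q(Y,w),\qquad Q(v)=v_1^2+v_2^2+\varsigma(v_3^2+v_4^2)+v_5^2+v_6^2 .
\]
Here $Y=Y(I)\in\R^5$ satisfies $\det\partial_{\hat y}Y>0$, and $w=w(p,s,y')$ satisfies $\partial_sw>0$.

For each $c\in\{0,\pi\}^5$ and for $\hat x$ near $c$, put
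\[
\xi=\Xi(I)(\hat x-c),\qquad\Xi=\big((\partial_{\hat y}Y)^{\mathsf T}\big)^{-1},
\]
and replace the angles $(q,\psi,x')$ by $(q,\psi,x')-(\partial_{(p,s,y')}Y)^{\mathsf T}\xi$. This is the cotangent lift of the change of actions $\hat y\mapsto Y$. It defines a symplectic \textit{chart at $c$}, in which $\xi$ is conjugate to $Y$ and the new angles are conjugate to $(p,s,y')$. The new angles differ from the old ones by real-valued functions, so admissibility is not affected.

There is a smooth family $(\Theta_I)_{I\in U}$ of diffeomorphisms of $\T^5$ such that $\Theta_I(\hat x)=c+\xi$ near each $c$. Indeed, since $\det\Xi>0$, the matrix $\Xi(I)$ is a product of matrices $M$ close to the identity, all constant but one. It suffices to compose the corresponding maps
\[
\hat x\mapsto\hat x+\sum_c\chi(\hat x-c)(M-\mathrm{id})(\hat x-c),
\]
where $\chi$ is a cut-off function at $0$.

\subsection{A magnetic field and a potential}

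Given $c$, put $b_j=\cos c_j=\pm1$. Let $V_0\in C^\infty(\T)$ be even, with $V_0'>0$ on $(0,\pi)$, and such that $V_0(c_j+t)=V_0(c_j)+\frac12b_jt^2$ for small $t$. Fix $\rho>0$ so small that this identity holds for $|t|<10\rho$, that the charts $\{|\xi|<10\rho\}$ are disjoint, and that $\Theta_I(\hat x)=c+\xi$ on them. Let $V_1\in C^\infty(\T)$ be even, with $V_1'>0$ on $(3\rho,\pi-3\rho)$ and $V_1'=0$ on the rest of $[0,\pi]$. Define
\[
V(\hat x,I)=V_0(u_1)+\dots+V_0(u_4)+V_1(u_5),\qquad u=\Theta_I(\hat x).
\]
The critical points of $V(\cdot,I)$ form one segment $\{\xi_1=\dots=\xi_4=0,\ |\xi_5|\leq3\rho\}$ in each chart.

For signs $b,b'$ let $B(b,b')=\frac12\sqrt{(4-b)(4-b')}$. Choose a smooth function $A(\hat x,I)\in\R^6$ which, on the part $\{|\xi|<5\rho\}$ of the chart at $c$, is equal to
\[
\big(-B(b_1,b_2)\,\xi_2,\ 0,\ -B(\varsigma b_3,\varsigma b_4)\,\xi_4,\ 0,\ 0,\ \xi_5\big).
\]
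For small $\sigma>0$ define
\[
v=(Y,w)-\sigma A,\qquad T_\sigma=\tfrac12Q(v)+\sigma^2V,\qquad H_\sigma=N_0(p+T_\sigma e_1,\,y').
\]
Then $H_\sigma\to N$ in $C^\infty$ as $\sigma\to0$. On $\{|\xi|<5\rho\}$ we have
\begin{equation}\label{eq:T}
T_\sigma=\mathrm{const}+E_1+\varsigma E_2+\tfrac12Y_5^2+\tfrac12(w-\sigma\xi_5)^2+\sigma^2V_1(c_5+\xi_5).
\end{equation}
Here $E_1$ is the quadratic form of Lemma \ref{lem:plane} in $(\xi_1,\xi_2,Y_1,Y_2)$ with signs $(b_1,b_2)$, and $E_2$ is the one in $(\xi_3,\xi_4,Y_3,Y_4)$ with signs $(\varsigma b_3,\varsigma b_4)$.

Fix a bounded family $\cK$ and a good set $D$.

\begin{lem}\label{lem:where}
As $\sigma\to0$, the following hold uniformly over the tori in $\cT(H_\sigma,\cK,D)$.
\begin{enumerate}[(i)]
\item The torus lies in the part $\{|\xi|\leq4\rho\}$ of one of the charts.
\item On the torus, $v=o(\sigma)$ and $\nabla N_0(p,y')=(\omega,0)+o(\sigma)$.
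\end{enumerate}
\end{lem}

\begin{proof}
We work in the original coordinates. By Lemma \ref{lem:compact}, it suffices to consider a sequence of tori, with $\sigma\to0$, that converges to a torus of $N$ with frequency in $D$. On the limit torus, $I$ and $\mathbf x=(\hat x,\psi)$ are constant. Call their values $I_\infty$ and $\mathbf x_\infty$.

The functions $p$, $s$, $y'$ and $T_\sigma$ are first integrals of $H_\sigma$. Hence $\varkappa=\partial_{p_1}N_0(p+T_\sigma e_1,y')$ is constant on each torus, and it lies between two fixed positive constants. The equations of motion contain
\[
\dot{\mathbf x}=\varkappa\,\partial_{(\hat y,s)}T_\sigma=Mv+O(\sigma^2),\qquad
\dot{\hat y}=-\varkappa\,\partial_{\hat x}T_\sigma=-\varkappa\sigma^2\partial_{\hat x}V+O(\sigma|v|),
\]
where $M$ is a matrix with uniformly bounded inverse. Thus $|v|\leq C(|\dot{\mathbf x}|+\sigma^2)$ and $|\dot{\hat y}|\leq C(\sigma|\dot{\mathbf x}|+\sigma^2)$. Differentiating the first equation and using $\partial_{\hat x}\partial_yT_\sigma=O(\sigma)$, we get $|\ddot{\mathbf x}|\leq C(\sigma|\dot{\mathbf x}|+\sigma^2)$. Landau's inequality along an orbit gives
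\[
\sup|\dot{\mathbf x}|^2\leq C\sup|\mathbf x-\mathbf x_\infty|\,\sup|\ddot{\mathbf x}|=o(1)\big(\sigma\sup|\dot{\mathbf x}|+\sigma^2\big).
\]
Therefore $\dot{\mathbf x}=o(\sigma)$, and $v=o(\sigma)$.

Averaging the equation for $\hat y$ now yields $[\partial_{\hat x}V]=o(1)$. So $\hat x_\infty$ is a critical point of $V(\cdot,I_\infty)$, which proves (i). Finally,
\[
(\dot q,\dot x')=\nabla N_0(p+T_\sigma e_1,y')+\varkappa\,\partial_{(p,y')}T_\sigma=\nabla N_0(p,y')+O(|v|+\sigma^2),
\]
and the mean of the left-hand side is $(\omega,0)$.
\end{proof}

\subsection{An action without twist}

Let $\sigma$ be small and put $a=2\sigma$. In case (a) we require that $a=1/(n+1)$ for an integer $n$. In case (b) we put $n=1$. In both cases $0<a<1/n$.

Split $D$ into finitely many disjoint compact sets of diameter less than $\sigma^2$. Together with the choice of the chart, this defines a partition of $\cT(H_\sigma,\cK,D)$. In each non-empty class pick a torus, let $(p_*,y'_*)$ be the value of $(p,y')$ on it, and put
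\[
\vartheta(s)=w(p_*,s,y_*')/\sigma .
\]
By Lemma \ref{lem:where}(ii), on the whole class we have $(p,y')=(p_*,y_*')+o(\sigma)$ and $w=\sigma\xi_5+o(\sigma)$. So, if $\sigma$ is small enough,
\begin{equation}\label{eq:centre}
|\xi_5-\vartheta(s)|<\rho
\end{equation}
on the support of the class. The function $\vartheta$ is increasing, and for $\sigma$ small there are points $s_\pm$ with $\vartheta(s_\pm)=\pm\rho$. Choose a function $W$ satisfying (N1) for these points, with $b=b_5$.

Fix such a $\sigma$. Choose pairwise disjoint compact neighbourhoods of the supports of the classes, on which $|\xi|<5\rho$ and \eqref{eq:centre} holds. Using cut-off functions, define Hamiltonians $H_{\sigma,\eta}$ that are equal to $H_\sigma+\eta W(s)$ near each of these neighbourhoods, with the corresponding $W$, and that tend to $H_\sigma$ as $\eta\to0^+$. By Lemma \ref{lem:compact}, for $\eta$ small each torus in $\cT(H_{\sigma,\eta},\cK,D)$ lies in one of the neighbourhoods. This defines a partition of $\cT(H_{\sigma,\eta},\cK,D)$.

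\begin{lem}\label{lem:plateau}
On every torus in $\cT(H_{\sigma,\eta},\cK,D)$ we have $|\xi_5|<2\rho$.
\end{lem}

\begin{proof}
As before, $p$, $s$, $y'$ and $\varkappa>0$ are constant on the torus. By \eqref{eq:T}, in the chart,
\[
\dot\psi=\varkappa\,(w-\sigma\xi_5)\,\partial_sw+\eta W'(s),\qquad
\dot Y_5=\varkappa\big(\sigma(w-\sigma\xi_5)-\sigma^2V_1'(c_5+\xi_5)\big).
\]
Both have zero mean, and therefore
\[
\varkappa\,\sigma\,\partial_sw\,[V_1'(c_5+\xi_5)]+\eta W'(s)=0 .
\]
If $s>s_+$, then $\xi_5>0$ on the torus by \eqref{eq:centre}. Hence $b_5V_1'(c_5+\xi_5)\geq0$, while $b_5W'(s)>0$. This contradicts the last identity. The case $s<s_-$ is symmetric. So $|\vartheta(s)|\leq\rho$, and the lemma follows from \eqref{eq:centre}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
Consider one of the classes. By Lemma \ref{lem:plateau}, the last term in \eqref{eq:T} is constant near its support. We make the following changes of variables there.

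First, we apply the time-one map of the function $-Y_5w/\sigma$. It replaces $\xi_5$ by $\xi_5-w/\sigma$, shifts the angles $(q,\psi,x')$ by real-valued functions, and fixes the other coordinates. In the new variables, the terms $\frac12Y_5^2+\frac12(w-\sigma\xi_5)^2$ become $\frac12(Y_5^2+\sigma^2\xi_5^2)$.

Second, we apply Lemma \ref{lem:plane} to $E_1$ and $E_2$. This gives
\[
T_\sigma=a(J_1+\varsigma J_2)+\Sigma,
\]
where $\Sigma$ depends only on three further pairs of conjugate variables. The map that forgets these three pairs and replaces $p$ by $p+\Sigma e_1$ is Poisson.

In case (b) we have $a(J_1-J_2)=aX$. In case (a) we have $1-a=na$, and so $a(J_1+J_2)=aX+J_2$. We then absorb the term $J_2$ by the symplectic change $(p,z_2)\mapsto(p+J_2e_1,\,z_2e^{-iq_1})$.

Composing these maps, we obtain a Poisson map $\Psi$, defined near the support of the class, which sends its tori to admissible maps and satisfies
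\[
H_{\sigma,\eta}=H'\circ\Psi,\qquad H'=N_0(p+aXe_1,\,y')+\eta W(s).
\]
The Hamiltonian $H'$ is the limit, as $\mu\to0$, of normal forms $H'+\mu(s)X$. These have signature $(l_+-6,l_-)$ in case (a), and weight $1$ in case (b). By the hypothesis and (F2), $H'$ is fragile. By Lemma \ref{lem:transfer}, $H_{\sigma,\eta}$ is fragile on $(\cK,D)$. Letting first $\eta$ and then $\sigma$ tend to $0$, we conclude by (F2) and (F1) that $N$ is fragile.
\end{proof}

\section{Lemmata}\label{sc:lemmata}

\begin{lem}\label{lem:compact}
Let $\cK=\cK(E,R)$, and suppose that $H_j\to H$ in $C^1$ on $E$. Then every sequence $(\omega_j,\phi_j)\in\cT(H_j,\cK)$ has a subsequence converging in $\R^d\times C^1$ to an element of $\cT(H,\cK)$. In particular, $\cT(H,\cK)$ and $\cF(H,\cK)$ are compact, and $|\cF(H,\cK)|$ is an upper semicontinuous function of $H$ in the $C^1$ topology.
\end{lem}

\begin{proof}
The family $\cK$ is compact in $C^1$ by the Arzel\`a--Ascoli theorem, and the vectors $\omega_j=[\partial_pH_j\circ\phi_j]$ are bounded. The invariance equation passes to the limit. It follows that every open neighbourhood of $\cF(H,\cK)$ eventually contains $\cF(H_j,\cK)$, which gives the last assertion.
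\end{proof}

\begin{lem}\label{lem:transfer}
Let $D$ be compact, and let a partition of $\cT(H,\cK,D)$ be given. Suppose that, near the support of the $i$-th class, $H=H_i\circ\Psi_i$, where $H_i$ is fragile and $\Psi_i$ is a Poisson map sending the tori of the class to admissible maps. Then $H$ is fragile on $(\cK,D)$.
\end{lem}

\begin{proof}
Choose compact neighbourhoods $E_i$ of the supports, and cut-off functions $\chi_i$ equal to $1$ near $E_i$. We take the supports of the $\chi_i$ compact, pairwise disjoint, and contained in the open sets where $H=H_i\circ\Psi_i$. Let $\mathcal N_i$ be the set of $\phi\in\cK$ with image in $E_i$ such that $\Psi_i\circ\phi$ is admissible. This is a neighbourhood in $\cK$ of the tori of the $i$-th class. By the chain rule, the maps $\Psi_i\circ\phi$ with $\phi\in\mathcal N_i$ belong to a bounded family $\cK_i$.

Take small functions $f_i$ for which $|\cF(H_i+f_i,\cK_i)|$ is small, and put $f=\sum_i\chi_i\cdot(f_i\circ\Psi_i)$. If the $f_i$ are small enough, then by Lemma \ref{lem:compact} every torus $\phi$ in $\cT(H+f,\cK,D)$ belongs to some $\mathcal N_i$. Then $\Psi_i\circ\phi$ is an invariant torus of $H_i+f_i$ with the same frequency. Hence
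\[
\cF(H+f,\cK)\cap D\subset\bigcup_i\cF(H_i+f_i,\cK_i). \qedhere
\]
\end{proof}

\begin{lem}\label{lem:local}
Let $N\in C^\infty(U)$ be non-degenerate. Let $H$ be either $N(I)$ with $I=(p,y)$, or a normal form \eqref{eq:nf}. Suppose that every $I_0\in U$ with $\nabla N(I_0)=(\omega_0,0)$ and $\omega_0$ non-resonant has a neighbourhood $U'$ such that the restriction of $H$ to $\{I\in U'\}$ is fragile. Then $H$ is fragile.
\end{lem}

\begin{proof}
Let $D$ be good. On a torus in $\cT(H,\cK,D)$ the function $I$ is constant, and $\nabla N(I)=(\omega,0)$. The values of $I$ so obtained form a compact set. This set is totally disconnected, because $D$ is so and $\nabla N$ is locally injective. It can therefore be split into finitely many disjoint compact sets, each contained in one of the neighbourhoods $U'$. Now apply Lemma \ref{lem:transfer}, with the identity maps, and (F1).
\end{proof}

\begin{lem}\label{lem:interp}
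Let $\omega$ satisfy \eqref{eq:dioph}, and suppose that $\|Z\|_{H^r}\leq C_0$ and $\nu=\|\pw Z\|\leq1$. Then
\[
\|\tilde Z\|\leq C\nu^{\frac r{r+\tau}},\qquad\|\pw^{-1}\tilde Z\|\leq C\nu^{\frac{r-\tau}{r+\tau}},
\]
where $C$ depends only on $C_0$, $\gamma$ and $d$. In particular, since $r>2\tau$, both $\|\tilde Z\|^2$ and $\|\tilde Z\|\,\|\pw^{-1}\tilde Z\|$ are $o(\nu)$ as $\nu\to0$.
\end{lem}

\begin{proof}
If $\nu=0$, then $\tilde Z=0$. Otherwise, splitting the Fourier series at $|k|=K$ gives
\[
\|\tilde Z\|\leq C(K^\tau\nu+K^{-r}),\qquad\|\pw^{-1}\tilde Z\|\leq C(K^{2\tau}\nu+K^{\tau-r}).
\]
Take $K=\nu^{-1/(r+\tau)}$.
\end{proof}

\begin{lem}\label{lem:plane}
Let $b,b'=\pm1$, $\sigma>0$ and $B=\frac12\sqrt{(4-b)(4-b')}$. After a linear symplectic change of variables, the quadratic form
\[
E=\tfrac12(Y_1+\sigma B\xi_2)^2+\tfrac12Y_2^2+\tfrac12\sigma^2(b\,\xi_1^2+b'\xi_2^2)
\]
becomes $2\sigma J+\Sigma$, where $J=\frac12|z|^2$ and $\Sigma$ depends only on the other pair of conjugate variables.
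\end{lem}

\begin{proof}
The equations of motion are
\[
\ddot\xi_1=\sigma B\dot\xi_2-\sigma^2b\,\xi_1,\qquad\ddot\xi_2=-\sigma B\dot\xi_1-\sigma^2b'\xi_2 .
\]
Their eigenvalues $i\sigma\lambda$ satisfy $(\lambda^2-b)(\lambda^2-b')=B^2\lambda^2$, so $\lambda^2=4$ or $\lambda^2=bb'/4$. The eigenvalues $\pm2i\sigma$ are thus simple. The corresponding real plane is symplectic, and $E$ splits along this plane and its symplectic orthogonal. On a non-zero orbit in the plane, the constant
\[
E=\tfrac12|\dot\xi|^2+\tfrac12\sigma^2(b\,\xi_1^2+b'\xi_2^2)
\]
equals the time average of $\frac12\sigma^2\big((4+b)\xi_1^2+(4+b')\xi_2^2\big)$, which is positive. Hence the restriction of $E$ to the plane is a positive definite form with frequency $2\sigma$.
\end{proof}

\section{Appendix: Gevrey perturbations}

Fix $\alpha>1$. Let $\mathcal G$ be the class of smooth functions for which
\[
\sup_{j}\ \sup_E\ L^{|j|}(j!)^{-\alpha}|\partial^jf|<\infty
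\]
for every compact set $E$ and every $L>0$, where $j$ runs over the multi-indices. With these seminorms, $\mathcal G$ is a Fr\'echet algebra on each open set. It contains the analytic functions and the Gevrey functions of any order less than $\alpha$, and in particular cut-off functions. It is stable under differentiation and under integration with respect to a parameter. It is also stable under composition and under inversion of local diffeomorphisms \cite{RS}. Consequently, the implicit function theorem and the Morse lemma with parameters hold in $\mathcal G$.

Redefine fragility by requiring the Hamiltonians and the perturbations to belong to $\mathcal G$, with smallness measured in $\mathcal G$. Choose $V_0,V_1,W,\mu,\kappa_j$ and all the cut-off functions in $\mathcal G$. Every other function in our construction is obtained from these and from $N$ by the operations just listed, and so belongs to $\mathcal G$.

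The topology enters the proofs in only two ways. First, we use the convergence of the families $H_\sigma$, $H_{\sigma,\eta}$, $H'+\mu X$, $H_\eta$ and $H_{\eta,\beta}$. The first is of class $\mathcal G$ jointly in $\sigma$ and the phase variables, and the others are affine in their last parameter, so they all converge in $\mathcal G$. Second, we use the continuity of linear maps of the form $f\mapsto\chi\cdot(f\circ\Psi)$, which holds in $\mathcal G$ by the closed graph theorem.

Thus Propositions \ref{prop:A} and \ref{prop:B} hold in $\mathcal G$. If $N$ is analytic, the functions $f_j$ in the proof of Theorem \ref{thm:family} can therefore be taken arbitrarily small in $\mathcal G$. The series defining $P$ then converges in $\mathcal G$, and $P$ is Gevrey of order $\alpha$.

\end{document}
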